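# Faster algorithms for minimum cost dijoins and connected orientations via push-relabel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimum cost dijoins, minimum cost $k$-arc-connected orientations, and minimum weight feedback arc sets in planar digraphs are classical applications of submodular flow. The fastest algorithms we know of for dijoins and planar feedback arc sets are Gabow's, from the 1990s. They take more than $n^{5/2}$ time even on sparse graphs. For a graph with $m$ edges and integer costs at most $W$, we compute a minimum cost $k$-arc-connected orientation in $k\,m^{5/3+o(1)}\log W$ expected time. This gives $m^{5/3+o(1)}\log W$ expected time for dijoins and $n^{5/3+o(1)}\log W$ expected time for planar feedback arc sets. For $k=1$ and for dijoins we also obtain a deterministic bound of $n\,m^{1+o(1)}\log^2 W$. We follow Quanrud's approach to matroid union: run matroid push-relabel up to a small height, then finish with augmenting paths found by an implicit search. The main work is to carry out each round and each search in almost linear time for the orientation matroid.

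## 1 Introduction

A *directed cut* of a weakly connected digraph is the set of arcs leaving a nonempty proper vertex set that no arc enters. A *dijoin* is a set of arcs meeting every directed cut. The Lucchesi–Younger theorem [LY78] gives a min-max formula for the cheapest dijoin. Under planar duality, dijoins become *feedback arc sets*, which meet every directed cycle.

A digraph is *$k$-arc-connected* if at least $k$ arcs enter every nonempty proper vertex set. An undirected graph has a $k$-arc-connected orientation exactly when it is $2k$-edge-connected [NW60]. In the *minimum cost orientation* problem, each edge has a cost for each direction, and we want the cheapest such orientation. The dijoin problem reduces to the case $k=1$.

All of these problems reduce to weighted matroid intersection [FT84]. However, one of the two matroids encodes the connectivity of the whole graph, and the natural way to test a single exchange takes linear time. Recent improvements in the oracle complexity of matroid intersection therefore do not translate into better running times here.

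Quanrud [Q23], building on Frank and Miklós [FM12], showed that matroid push-relabel gives fast algorithms for packing and covering bases. We apply that approach to orientations, which [Q23] does not consider.

### 1.1 Outline of results

Graphs have $n$ vertices and $m$ edges and may have parallel edges. Costs are integers in $[0,W]$, where $W\ge2$. Arithmetic on $O(\log(mW))$-bit integers takes constant time. The randomized algorithms always return an optimum solution.

**Theorem 1.** *A minimum cost $k$-arc-connected orientation of a $2k$-edge-connected graph can be computed in $k\,m^{5/3+o(1)}\log W$ expected time.*

**Theorem 2.** *For $k=1$, it can also be computed deterministically in $n\,m^{1+o(1)}\log^2W$ time.*

For constant $k$, Gabow's scaling algorithm [G93] takes
$$O\big(\min\{m^{1/2},n^{2/3}\}\,nm\log(nW)\big) \tag{1}$$
time. For general $k$, Iwata and Kobayashi [IK10] obtain $O(k^3n^3+kn^2m)$.

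**Corollary 3.** *A minimum cost dijoin can be computed in $m^{5/3+o(1)}\log W$ expected time, and deterministically in $n\,m^{1+o(1)}\log^2W$ time. A minimum weight feedback arc set of a simple planar digraph can be computed in $n^{5/3+o(1)}\log W$ expected time.*

For dijoins, Frank [F81] gave an $O(n^3m)$-time algorithm. Gabow improved this to $O(n^2m)$, or alternatively $O(n)$ matrix multiplications [G95], and also obtained the bound (1) [G93]. For planar feedback arc sets these results give $O(n^3)$ and $O(n^{5/2}\log(nW))$.

For $m\le n^2$ and polynomially bounded costs, the better of our two bounds improves (1) by a factor of at least $n^{2/3-o(1)}$. We know of no earlier subquadratic algorithm for planar feedback arc set, even with unit weights. Our bounds are not strongly polynomial, and we leave open whether almost linear time is possible.

### 1.2 Discussion and overview of technical ideas

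The ground set consists of the $2m$ ways to direct a single edge. One matroid picks one direction per edge. The other, the *orientation matroid*, requires the resulting in-degrees to be those of some $k$-arc-connected orientation. We keep one base of each and work to make them equal.

**Truncated push-relabel.** As in [Q23], elements have levels, and the bases must span the upper level sets. Stopping at height $H$ leaves $O(m/H)$ misplaced elements. Costs are handled by the weight splitting and scaling scheme of [FZ95, SI95]. We process the misplaced elements in batches, using the auction rule of Blikstad and Tu [BT25]. This takes $O(H^2)$ maximum weight base computations followed by $O(m/H)$ augmentations. Section 3 is an adaptation of these known techniques. Our contribution is to implement both steps in $k\,m^{1+o(1)}$ time.

**Randomized rounding.** A base of the orientation matroid is certified by $2k$ spanning trees and a flow. Around the current trees we build a flow network that contains every base, along with some spurious solutions. We solve it and take a random step toward the solution that is correct in expectation. After $O(\log^2m)$ steps, the solution is likely to be the optimum base.

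This step is inspired by Chandrasekaran and Sagar [CS26]. They use a flow built around a spanning tree to select edges that, together with the tree, split into two spanning trees. We use a different network, based on centroid decomposition, which can be attached to a larger flow problem.

**Augmenting paths.** The algorithms in [Q23] never list the exchange graph. Their marked sets and spans only grow, so for forests one union-find structure per level suffices. We show that in the orientation matroid, an element is exchangeable with a marked element exactly when a certain arc lies on a directed cycle. Marking an element inserts one arc. Incremental strong components can then take the place of union-find.

Arc lengths are a further obstacle, as they are in the oracle model [T22]. We group weights into windows at logarithmically many scales and obtain distances up to a factor of $4$. Repeated reweighting makes them exact, in the spirit of [KS97].

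### 1.3 Organization

- Section 2 gives definitions and the results we cite.
- Section 3 presents the push-relabel algorithm and proves the main results from two subroutines.
- Section 4 computes maximum weight bases.
- Section 5 computes augmenting paths.

## 2 Preliminaries

We refer to [S03] for background on matroids, including the following fact. For a vector $p$ and a set $A$, we write $p(A)=\sum_{a\in A}p(a)$. We identify sets with their indicator vectors.

**Fact 4.** *Let $S$ be a base of a matroid.*

(a) *$S$ has maximum $p$-weight if and only if $p(g)\ge p(h)$ whenever $S-g+h$ is a base.*

(b) *Let $g_1,\dots,g_t\in S$ and $h_1,\dots,h_t\notin S$ be distinct. Suppose that every $S-g_i+h_i$ is a base, and that $S-g_i+h_j$ is not a base for $i<j$. Then making all $t$ exchanges gives a base.*

Let $G=(V,E)$ be loopless and $2k$-edge-connected, with $n\ge2$. Note that $kn\le m$. Fix a root $r\in V$. For $X\subseteq V$, let $i(X)$ count the edges inside $X$, and let $d(X)$ count the edges with exactly one end in $X$.

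The *elements* are the pairs in $N=\{(e,v): e\in E,\ v\in e\}$. The element $(e,v)$ stands for directing $e$ toward $v$, and it has cost $c(e,v)$. The *mate* $\bar h$ of an element $h$ is the other element of the same edge. Let $N_X=\{(e,v)\in N:v\in X\}$, and define
$$P=\big\{s\in[0,1]^N:\ s(N)=m,\ \ s(N_X)\ge i(X)+k\ \text{ for all }\emptyset\ne X\subsetneq V\big\}.$$
The all-$\frac12$ vector lies in $P$, since $d(X)\ge 2k$.

**Fact 5** ([FT84, F84]). *Let $\mathcal C$ be a family of subsets of $N$, and let $\varphi:\mathcal C\to\mathbb Z$. Suppose that whenever $A,B\in\mathcal C$ satisfy $A\cap B\neq\emptyset$ and $A\cup B\ne N$, we have $A\cap B,\,A\cup B\in\mathcal C$ and $\varphi(A)+\varphi(B)\ge\varphi(A\cap B)+\varphi(A\cup B)$. If $\{s\in[0,1]^N: s(N)=m,\ s(A)\le\varphi(A)\text{ for }A\in\mathcal C\}$ is nonempty, then it is the convex hull of the bases of a matroid.*

The inequalities of $P$ can be rewritten as $s(N_Y)\le m-i(V\setminus Y)-k$, and $i$ is supermodular. Hence $P$ is the base polytope of a matroid $M_1$, the *orientation matroid*.

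Let $M_2$ be the partition matroid whose bases contain one element of each edge. A base $S$ of $M_2$ is an orientation, and $|S\cap N_X|-i(X)$ of its arcs enter $X$. So the common bases of $M_1$ and $M_2$ are exactly the $k$-arc-connected orientations.

We use three deterministic graph algorithms.

**Fact 6** ([G95b]). *Given a digraph with $m$ arcs and a root $r$, one can test in $O(km\log n)$ time whether at least $k$ arcs enter every nonempty subset of $V-r$. If so, one also obtains $k$ arc-disjoint spanning trees (ignoring directions) whose union has in-degree $0$ at $r$ and $k$ at every other vertex.*

**Fact 7** ([B+23]). *In a network with $m$ arcs and polynomially bounded integer capacities, costs and supplies, an integral minimum cost flow can be computed in $m^{1+o(1)}$ time.*

**Fact 8** ([C+24]). *The strongly connected components of a digraph can be maintained explicitly under $m$ arc insertions in $m^{1+o(1)}$ total time.*

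In Fact 8 we can also report each arc at the moment it first lies on a cycle. To do so, check each arc when it is inserted. Whenever two components merge, scan the arcs incident to the one with fewer nodes. Each arc is scanned $O(\log m)$ times.

## 3 Matroid push-relabel for orientations

### 3.1 Components of the framework

The algorithm runs in phases. A phase receives weights $w\in\mathbb Z^N$, to be maximized, and a *reference* $(q_1,q_2,s_0)$ with *error* $\Delta$. This means that:

- $q_1,q_2\in\mathbb Z^N$ and $\|q_1+q_2-w\|_\infty\le\Delta$;
- for $j=1,2$, the point $s_0$ maximizes $q_j$ over the base polytope of $M_j$.

The phase maintains vectors $p_1,p_2\in\mathbb Z^N$ and bases $S_1$ of $M_1$ and $S_2$ of $M_2$. Elements of $S_1\setminus S_2$ are *surplus*, and elements of $S_2\setminus S_1$ are *deficient*. The *level* of an element $h$ is $\ell(h)=q_1(h)-p_1(h)$. We keep three invariants.

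- **(I)** All levels are nonnegative, and deficient elements have level $0$.
- **(II)** For $j=1,2$, the base $S_j$ has maximum $p_j$-weight in $M_j$. Equivalently, for every $\theta$, the elements of $S_j$ of weight at least $\theta$ span all elements of weight at least $\theta$.
- **(III)** $w\le p_1+p_2\le w+1$ in every coordinate.

Initially $p_1=q_1$ and $p_2=w-q_1$, and the bases are chosen to satisfy (II). The phase ends when $S_1=S_2$.

### 3.2 Bounding the surplus via the invariants

Let $L=2m(\Delta+1)$.

**Lemma 9.** *Under the invariants, the levels of the surplus elements sum to at most $L$.*

*Proof.* Let $\ell'=p_2-q_2$. By (III), $\|\ell-\ell'\|_\infty\le\Delta+1$.

Since $s_0$ maximizes $q_1$ and $S_1$ maximizes $p_1$, we have $\ell(S_1)\le\langle\ell,s_0\rangle$. Since $s_0$ maximizes $q_2$ and $S_2$ maximizes $p_2$, we have $\langle\ell',s_0\rangle\le\ell'(S_2)$. Both $s_0$ and $S_2$ have coordinate sum $m$. Therefore
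$$\ell(S_1)\le\langle\ell,s_0\rangle\le\langle\ell',s_0\rangle+L/2\le\ell'(S_2)+L/2\le\ell(S_2)+L.$$
By (I), $\ell(S_1)-\ell(S_2)=\ell(S_1\setminus S_2)$. ∎

### 3.3 Push-relabel in batches

We need two subroutines, which are proved in Sections 4 and 5.

**Lemma 10.** *Given an ordering of $N$, the base of $M_1$ chosen by the greedy algorithm in that order can be computed in $k\,m^{1+o(1)}$ expected time.*

**Lemma 11.** *Suppose the invariants hold and $S_1\ne S_2$. In $k\,m^{1+o(1)}\log^2L$ deterministic time, one can reduce the number of surplus elements by one, while preserving the invariants and the sum $p_1+p_2$.*

Fix a height $H$, and call a surplus element *active* if its level is less than $H$. While at least $m/H$ elements are active, we execute the following round, whose update rule is from [BT25].

> 1. Let $A_1$ be the set of active elements with $p_1+p_2=w+1$, and let $A_2$ be the set of the other active elements.
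> 2. Decrease $p_1$ by one on $A_1$, and increase $p_2$ by one on $A_2$.
> 3. For $j=1,2$, replace $S_j$ by the greedy base in order of decreasing $p_j$. Break ties in favor of the old $S_j$.

**Lemma 12.** *The rounds preserve the invariants. There are at most $4H^2$ rounds, and at most $(m+L)/H$ surplus elements remain afterward.*

*Proof.* Invariants (II) and (III) are immediate. For (I), levels rise only on $A_1$, so it suffices to show that no element becomes deficient.

We first claim that every $g\in S_1\setminus A_1$ stays in $S_1$. An element that precedes $g$ in the new order either belongs to the old $S_1-g$ or had strictly greater weight than $g$ before the round. By (II), the old $S_1-g$ spans it in both cases. So the elements preceding $g$ do not span $g$, and the greedy algorithm selects $g$.

Now let $h$ belong to the new $S_2$. If $h$ was not in the old $S_2$, then its $p_2$-weight increased, so $h\in A_2$ and $h$ stays in $S_1$. If $h$ was in both old bases, then it was not active, and again it stays in $S_1$. Otherwise $h$ was already deficient. This proves (I).

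An element alternates between $A_2$ and $A_1$ over the rounds in which it is active. It is therefore active in at most $2H$ rounds. Hence there are at most $2m\cdot2H/(m/H)=4H^2$ rounds. At the end, fewer than $m/H$ elements are active. By Lemma 9, at most $L/H$ surplus elements are inactive. ∎

### 3.4 Putting it all together

*Proof of Theorem 1.* Consider a phase with $\Delta=2$, so that $L=6m$. Apply Lemma 12 with $H=\lceil m^{1/3}\rceil$, and then apply Lemma 11 until $S_1=S_2$. Each subroutine is called $O(m^{2/3})$ times, so the phase takes $k\,m^{5/3+o(1)}$ expected time.

Let $w_b=\lfloor-(m+1)c/2^b\rfloor$. Run one phase for each $b$ from $\lceil\log_2((m+1)W)\rceil$ down to $0$.

In the first phase all weights are $-1$ or $0$. The reference is $q_1=q_2=0$ together with the all-$\frac12$ vector. If the phase for $w_{b+1}$ ends with $p_1,p_2$ and a common base $S$, then the next reference is $(2p_1,2p_2,S)$. Its error is at most $2$, by (III) and because $w_b-2w_{b+1}\in\{0,1\}^N$.

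Let $S$ be the final common base, and let $S'$ be any common base. By (II) and (III),
$$w_0(S')\le(p_1+p_2)(S')\le(p_1+p_2)(S)\le w_0(S)+m.$$
Thus $c(S)\le c(S')+m/(m+1)$. Costs are integers, so $S$ is optimal. ∎

*Proof of Theorem 2.* Let $w=-c$, and let $S_2$ give each edge its cheaper direction. Compute a strongly connected orientation by depth-first search. Keep an in-arborescence and an out-arborescence of it at $r$, and direct all other edges as in $S_2$. The resulting orientation $S_1$ is strongly connected, and $|S_1\setminus S_2|\le2n$.

Use the reference $(0,0,S_1)$ with $\Delta=W$, so that $p_1=0$ and $p_2=w$. At most $2n$ applications of Lemma 11 give a common base. Since $p_1+p_2=w$ throughout, this base is optimal by (II). ∎

*Proof of Corollary 3.* A set $J$ of arcs is a dijoin if and only if adding the reverses of its arcs makes the digraph strongly connected.

Discard loops, and replace each arc $(u,v)$ by two parallel edges. Directing either edge toward $v$ is free. Directing the first toward $u$ costs $nW$, and directing the second toward $u$ costs the same as the original arc. The resulting graph is 2-edge-connected.

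Any spanning tree is a dijoin of cost less than $nW$. So an optimal strongly connected orientation reverses no first edge, and its reversed second edges form a minimum cost dijoin.

Finally, the directed cycles of a connected plane digraph correspond to the minimal directed cuts of its dual. Its feedback arc sets therefore correspond to the dijoins of the dual, which has $O(n)$ arcs. ∎

## 4 Maximum weight bases via randomized rounding

This section proves Lemma 10.

### 4.1 Describing bases by trees and flows

The *main network* has two nodes $x',x''$ for each $x\in V\cup E$. For each element $h=(e,v)$ it has three arcs of capacity one:
$$e'\to v',\qquad v'\to v'',\qquad v''\to e''.$$
The middle one is *the arc of $h$*. The *trace* of a flow is the vector in $[0,1]^N$ of its values on the middle arcs.

Let $t=(t_1,\dots,t_{2k})$ be a tuple of vectors in $\mathbb R^E$, each with coordinate sum $n-1$. A flow is *feasible for $t$* if it obeys the capacities and has the following net outflows.

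| Node | Net outflow |
|---|---|
| $e'$ | $1-\sum_{j\le k}t_j(e)$ |
| $v'$ and $v''$, for $v\ne r$ | $k$ each |
| $r'$ and $r''$ | $0$ |
| $e''$ | $-1-\sum_{j>k}t_j(e)$ |

The net outflows of the nodes $x'$ sum to $m$. So the trace $s$ of any feasible flow satisfies $s(N)=m$.

**Lemma 13.**

(a) *If every $t_j$ is a convex combination of spanning trees, then the trace of every flow feasible for $t$ lies in $P$.*

(b) *In $k\,m^{1+o(1)}$ time, one can test whether a set $S$ of $m$ elements is a base of $M_1$. If it is, one obtains a tuple $T$ of $2k$ spanning trees and an integral flow that is feasible for $T$ and has trace $S$.*

(c) *In $O(km\log n)$ time, one can sample a tuple $T^0$ of $2k$ spanning trees such that some flow is feasible for $\mathbb E[T^0]$.*

*Proof.* (a) Let $s$ be the trace, and let $\emptyset\ne X\subseteq V-r$. Each $t_j$ puts total weight at most $|X|-1$ on the edges inside $X$. Counting flow at the nodes $v'$ with $v\in X$ gives
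$$s(N_X)\ge k|X|+i(X)-k(|X|-1)=i(X)+k.$$
Counting flow at the nodes $v''$ with $v\in X$ gives
$$s(N_X)+k|X|\le i(X)+k(|X|-1)+d(X).$$
Since $m=i(X)+d(X)+i(V\setminus X)$, the second inequality says that $s(N_{V\setminus X})\ge i(V\setminus X)+k$. These are all the inequalities of $P$.

(b) Use a flow computation to look for an orientation in which each vertex $v$ has in-degree $|S\cap N_{\{v\}}|$. If $S$ is a base, one exists by Hall's theorem, because $i(X)\le|S\cap N_X|$ for all $X$. In any such orientation, $|S\cap N_X|-i(X)$ arcs enter $X$. So $S$ is a base if and only if the orientation exists and is $k$-arc-connected.

Test this by applying Fact 6 to the orientation and to its reverse. If the test succeeds, we obtain disjoint trees $T_1,\dots,T_k$ with total in-degree $k$ at each $v\ne r$. We also obtain disjoint trees $T_{k+1},\dots,T_{2k}$ with total out-degree $k$ at each $v\ne r$.

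Send one unit along the arc of each element of $S$. Then, for each edge $e$ directed from $u$ to $v$, send one unit along:

- $e'\to v'$, unless $e$ belongs to one of the first $k$ trees;
- $v''\to e''$;
- $u''\to e''$, if $e$ belongs to one of the last $k$ trees.

This flow has the required net outflows.

(c) Double every edge and direct the two copies oppositely. This orientation is $2k$-arc-connected. Apply the construction in (b) to it, with $2k$ in place of $k$. We get two lists of $2k$ trees, each of which projects to a spanning tree of $G$, and a flow.

Identify the two copies of every edge and halve the flow. The result is feasible for the tuple whose first $k$ entries all equal the average of the first list, and whose last $k$ entries all equal the average of the second. Draw each tree of $T^0$ uniformly from the appropriate list. ∎

### 4.2 An exchange network for one spanning tree

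Let $T$ be a single spanning tree of $G$, and take its centroid decomposition. The first *piece* is $T$. Each piece $Q$ with at least two vertices has a centroid $z$. The components of $Q-z$, called *branches*, have at most half as many vertices as $Q$. They are the pieces at the next depth. Fix an order of the branches of each piece. Pieces at the same depth are vertex-disjoint, and centroids occur at no more than $\lceil\log_2n\rceil$ depths.

We define an acyclic network $\Gamma(T)$. Its *entries* are the edges of $E\setminus T$, and its *exits* are the edges of $T$. For each piece $Q$ with centroid $z$, and each vertex $x\ne z$ of $Q$, it has an *inner node* $(z,x)$ of capacity one. Its arcs, also of capacity one, are as follows.

- Let $x^+$ be the neighbor of $x$ on the tree path to $z$. There is an arc from $(z,x)$ to the exit $xx^+$. If $x^+\ne z$, there is also an arc from $(z,x)$ to $(z,x^+)$.
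- For an entry $f=uv$, let $z$ be the centroid of least depth on the tree path from $u$ to $v$. There are arcs from $f$ to $(z,u)$ and to $(z,v)$. We omit the arc for an endpoint equal to $z$.

The network has size $O(m+n\log n)$ and can be built in $O(m\log n)$ time. If an entry $f$ reaches an exit $e$, then $e$ lies on the tree path of $f$, so $T-e+f$ is a spanning tree.

The next lemma says that the network can move $T$ to any other tree.

**Lemma 14.** *For every spanning tree $T^*$, the network $\Gamma(T)$ has $|T^*\setminus T|$ node-disjoint paths from $T^*\setminus T$ to $T\setminus T^*$.*

*Proof.* Suppose not. By Menger's theorem, some set $Z$ of fewer than $|T^*\setminus T|$ nodes meets all such paths.

Label each entry and each exit by its pair of endpoints, and label $(z,x)$ by the pair $\{z,x\}$. For every node other than an exit, the labels of its out-neighbors form a path between the two vertices of its own label. Let $\Lambda$ be the graph on $V$ whose edges are the labels of $Z$ and the edges of $T\cap T^*$.

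We claim that if every path from a node $a$ to $T\setminus T^*$ meets $Z$, then $\Lambda$ connects the two vertices of the label of $a$. We use induction in reverse topological order. The claim is clear if $a\in Z$. If $a\notin Z$ is an exit, then $a\in T\cap T^*$. Otherwise the hypothesis holds for every out-neighbor of $a$, and the claim for $a$ follows.

Hence $\Lambda$ connects the endpoints of every edge of $T^*$, so $\Lambda$ is connected. But $\Lambda$ has at most $|Z|+|T\cap T^*|<n-1$ edges, a contradiction. ∎

Conversely, every flow splits into a few valid moves. Let $\kappa=2\lceil\log_2n\rceil$.

**Lemma 15.** *Decompose an integral flow in $\Gamma(T)$ into paths, and regard a path from $f$ to $e$ as the exchange that adds $f$ and removes $e$. In time linear in the size of $\Gamma(T)$, the paths can be partitioned into $\kappa$ classes, some possibly empty, so that making all exchanges of any one class gives a spanning tree.*

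*Proof.* Consider a path that leaves $f=uv$ through $(z,u)$. Either $v=z$, or $v$ lies in a different branch from $u$. Call the path *descending* if $v=z$ or the branch of $v$ precedes that of $u$. Otherwise call it *ascending*. Classify the paths by this direction and by the depth of $z$.

Fix a descending class. The ascending case is the same with the order of the branches reversed. The pieces at this depth are vertex-disjoint subtrees of $T$. So it suffices to show that the exchanges turn each such piece $Q$ into another tree on the same vertices.

Root $Q$ at its centroid $z$, and delete the removed edges. Consider a resulting component that does not contain $z$, and let $x$ be its top vertex. The edge $xx^+$ was removed by a path
$$f\to(z,u)\to\dots\to(z,x)\to xx^+,\qquad f=uv.$$
Inner nodes have capacity one, so no other path removes an edge between $u$ and $x$. Thus $u$ lies in this component, and $f$ joins the component to $z$ or to an earlier branch.

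By induction on the order of the branches, every vertex is connected to $z$ after the exchanges. The number of edges has not increased, so the result is a tree. ∎

### 4.3 Rounding toward the optimum

Given a tuple $T=(T_1,\dots,T_{2k})$ of spanning trees, the *extended network* consists of the main network and all the networks $\Gamma(T_j)$. The entry or exit $e$ of $\Gamma(T_j)$ is identified with $e'$ if $j\le k$, and with $e''$ if $j>k$. The required net outflows are those for $T$, and they are zero at inner nodes. Node capacities are enforced by splitting nodes. The total size is $O(km\log n)$.

Consider a flow in the extended network. Each unit that passes through $\Gamma(T_j)$ from $f$ to $e$ has the same effect on the main network as increasing $t_j(f)$ by one and decreasing $t_j(e)$ by one. So the restriction of the flow to the main network is feasible for the tuple $t$ given by
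$$t_j=T_j+\sum_{\text{paths }f\leadsto e\text{ in }\Gamma(T_j)}(\text{flow on the path})\,(\mathbf 1_f-\mathbf 1_e). \tag{2}$$
Combining Lemma 13(b) with Lemma 14 gives the following.

**Lemma 16.** *For every tuple $T$ of spanning trees, every base of $M_1$ is the trace of an integral flow in the extended network of $T$.* ∎

*Proof of Lemma 10.* Give the elements the weights $p=2m,2m-1,\dots,1$ in the prescribed order. The greedy base $S^*$ is the unique base of maximum weight, and $p(S^*)\le2m^2$.

Sample $T^0$ by Lemma 13(c). For $a=1,2,\dots$, do the following.

> 1. Compute an integral flow in the extended network of $T^{a-1}$ whose trace has maximum $p$-weight. Let $y^a$ be its restriction to the main network, let $s^a$ be its trace, and let $t^a$ be given by (2).
> 2. For each tree, choose one of the $\kappa$ classes of Lemma 15 uniformly at random and make its exchanges. Let $T^a$ be the new tuple.

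By Lemma 16, we always have $\langle p,s^a\rangle\ge p(S^*)$. Let $\eta=1/\kappa$. Each exchange is made with probability $\eta$, so
$$\mathbb E[T^a]=(1-\eta)\,\mathbb E[T^{a-1}]+\eta\,\mathbb E[t^a].$$

For the analysis only, let $\bar y^0$ be the flow from Lemma 13(c), and define
$$\bar y^a=(1-\eta)\,\bar y^{a-1}+\eta\,\mathbb E[y^a].$$
Feasibility is a system of linear constraints in the flow and the tuple jointly. By induction, $\bar y^a$ is feasible for $\mathbb E[T^a]$. By Lemma 13(a), its trace $\bar s^a$ lies in $P$. Also by induction,
$$p(S^*)-\langle p,\bar s^a\rangle\le\gamma_a,\qquad\text{where }\gamma_a=2m^2(1-\eta)^a.$$

Write $\bar s^a$ as a convex combination of bases. Every base other than $S^*$ has weight at most $p(S^*)-1$, so those bases have total coefficient at most $\gamma_a$. Hence $\bar s^a(N\setminus S^*)\le m\gamma_a$.

Now $s^a$ is a set of $m$ elements, and $\bar s^a\ge\eta\,\mathbb E[s^a]$ in every coordinate. Therefore
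$$\Pr[s^a\ne S^*]\le\mathbb E\big[s^a(N\setminus S^*)\big]\le\kappa m\gamma_a.$$
This is at most $1/2$ after $O(\log^2m)$ iterations. Each iteration takes $k\,m^{1+o(1)}$ time by Fact 7.

We then check the last trace. Lemma 13(b) tests whether it is a base, and Lemma 18(a) below tests whether it has maximum weight. Both tests are deterministic. If either fails, we start over. The expected number of attempts is at most two. ∎

## 5 Faster augmentation via implicit search

This section proves Lemma 11.

### 5.1 Exchanges as directed cycles

Fix a base $S$ of $M_1$, together with trees $T$ and a flow $y$ from Lemma 13(b). Regard $y$ as a flow in the extended network of $T$ that is zero on every $\Gamma(T_j)$. Its residual graph contains the arc of each $h\notin S$ and the reversed arc of each $g\in S$.

For $R\subseteq S$, let $\mathcal D(R)$ be this residual graph with the reversed arcs of the elements of $S\setminus R$ deleted.

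**Lemma 17.** *Let $h\notin S$. The arc of $h$ lies on a directed cycle of $\mathcal D(R)$ if and only if $S-g+h$ is a base for some $g\in R$.*

*Proof.* Suppose $S-g+h$ is a base, where $g\in R$. By Lemma 16, it is the trace of a flow $y^*$ in the extended network. The difference $y^*-y$ is a circulation in the residual graph of $y$. Among the arcs of elements, it uses exactly the arc of $h$ and the reversed arc of $g$. So it decomposes into cycles of $\mathcal D(R)$, one of which contains the arc of $h$.

Conversely, suppose such a cycle exists, and push a small amount $\varepsilon>0$ around it. Each path through $\Gamma(T_j)$ describes a valid single exchange. So for small $\varepsilon$, every $t_j$ in (2) is a convex combination of spanning trees. By Lemma 13(a), the new trace is a convex combination of bases.

This trace equals $1$ on $S\setminus R$ and is positive on $h$. Hence some base contains $(S\setminus R)+h$. The circuit in $S+h$ therefore contains some $g\in R$, and $S-g+h$ is a base. ∎

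### 5.2 Searching within windows

**Lemma 18.** *Let $S$ be a base of $M_1$, and let $p\in\mathbb Z^N$.*

(a) *One can test in $k\,m^{1+o(1)}$ time whether $S$ has maximum $p$-weight.*

(b) *Suppose that it does, and fix a partition of $\mathbb Z$ into intervals. The following operation can be supported, at most once for each $g\in S$, in $k\,m^{1+o(1)}$ total time.*

> **Mark$(g)$:** *report every $h\notin S$ not reported before such that $S-g+h$ is a base and $p(g),p(h)$ lie in the same interval.*

*Proof.* Let $\mathcal D_\theta=\mathcal D(\{g\in S:p(g)\le\theta\})$. For an arc $a$ of $\mathcal D(S)$, let $\tau(a)$ be the least $\theta$ such that $a$ lies on a cycle of $\mathcal D_\theta$, allowing $\pm\infty$. We compute all these values by Fact 8, inserting the reversed arcs in increasing order of weight.

For $h\notin S$, write $\tau(h)$ for the value of its arc. By Lemma 17,
$$\tau(h)=\min\{p(g):S-g+h\text{ is a base}\}.$$
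By Fact 4(a), $S$ has maximum weight if and only if $\tau(h)\ge p(h)$ for all $h\notin S$. This proves (a).

For (b), consider an interval $I=[\alpha,\beta]$. Form a digraph $\mathcal D^I$ from the arcs $a$ with $\tau(a)\in I$, by contracting the strong components of $\mathcal D_{\alpha-1}$ and dropping isolated nodes. If the reversed arc of an element $g$ with $p(g)\in I$ belongs to $\mathcal D^I$, we withhold it until $g$ is marked. We report an element $h\notin S$ with $p(h)\in I$ when its arc first lies on a cycle of $\mathcal D^I$.

Each arc belongs to at most one of these digraphs. We build all of them by replaying the component merges in order with a union-find structure. We then run Fact 8 on their disjoint union. This gives the time bound.

For correctness, let $R$ be the set of marked elements with weight in $I$. Let $R^+=R\cup\{g\in S:p(g)<\alpha\}$, so that
$$\mathcal D_{\alpha-1}\subseteq\mathcal D(R^+)\subseteq\mathcal D_\beta.$$
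Every arc on a cycle of $\mathcal D(R^+)$ has $\tau\le\beta$, and the arcs with $\tau<\alpha$ lie inside contracted components. Each contracted component is strongly connected in $\mathcal D(R^+)$.

Now let $h\notin S$ have $p(h)\in I$, so that $\tau(h)\ge\alpha$. By the preceding paragraph, its arc lies on a cycle of the current $\mathcal D^I$ if and only if it lies on a cycle of $\mathcal D(R^+)$. By Lemma 17, this holds if and only if $S-g+h$ is a base for some $g\in R^+$. Any such $g$ has $p(g)\ge p(h)\ge\alpha$, so it belongs to $R$. Thus $h$ is reported exactly when the first suitable $g$ is marked. ∎

### 5.3 Setting up the auxiliary graph

We return to the setting of Section 3. The *auxiliary graph* has node set $N$ and two types of arcs.

1. An arc $g\to h$ of length $p_1(g)-p_1(h)$, whenever $g\in S_1$, $h\notin S_1$, and $S_1-g+h$ is a base of $M_1$.
2. An arc $h\to\bar h$ of length $p_2(\bar h)-p_2(h)$, for each $h\notin S_2$.

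By Fact 4(a), invariant (II) says precisely that all lengths are nonnegative. Let $D$ be the distance from the set of surplus elements to the set of deficient elements.

Call $\delta\in\mathbb Z_{\ge0}^N$ a *valid relabeling* if it vanishes on the deficient elements and satisfies $\delta(x)-\delta(y)\le\operatorname{len}(x\to y)$ on every arc. To *apply* $\delta$, subtract it from $p_1$ and add it to $p_2$. This decreases the length of each arc $x\to y$ by $\delta(x)-\delta(y)$ and raises the levels by $\delta$. So it preserves all three invariants and the sum $p_1+p_2$.

**Lemma 19.** *If $S_1\neq S_2$, then $D\le L$.*

*Proof.* Suppose that $D>L$, possibly with $D=\infty$. Let $\operatorname{dist}(x)$ be the distance from the surplus elements to $x$. Then $\delta=\max\{0,L+1-\operatorname{dist}\}$ is a valid relabeling. Applying it raises every surplus element above level $L$, contradicting Lemma 9. ∎

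### 5.4 Reducing the distance to zero

**Lemma 20.** *In $k\,m^{1+o(1)}\log L$ time, one can either determine that $D=0$ or apply a valid relabeling after which the distance is at most $3D/4$.*

*Proof.* We first define rounded lengths. The *windows of scale $-1$* are the single integers. For $0\le j\le\lceil\log_2L\rceil$, the *windows of scale $j$* are the intervals $[a2^j,(a+2)2^j)$ with $a\in\mathbb Z$. Two integers that differ by at most $2^j$ share a window of scale $j$. Two integers that share such a window differ by less than $2^{j+1}$.

Let $\lambda_{-1}=0$, $\lambda_0=1$, and $\lambda_j=2^{j-1}$ for $j\ge1$. An arc $g\to h$ of type 1 gets rounded length $\lambda_j$, where $j$ is the least scale at which $p_1(g)$ and $p_1(h)$ share a window. If there is no such scale, then the arc has length greater than $L$, and we omit it. Arcs of type 2 keep their lengths. On every remaining arc, the rounded length $\operatorname{len}'$ is an integer with
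$$\operatorname{len}/4\le\operatorname{len}'\le\operatorname{len}.$$

Next we compute the exact distances $\operatorname{dist}'$ from the surplus elements under $\operatorname{len}'$. The windows of each scale form at most two partitions of $\mathbb Z$. Create one structure from Lemma 18(b) for each partition, and run Dijkstra's algorithm, relaxing the arcs of type 2 directly.

When an element $g\in S_1$ is settled, add one event to the priority queue for each structure. Its key is $\operatorname{dist}'(g)+\lambda_j$, where $j$ is the scale of the structure. When the event is extracted, call Mark$(g)$ in that structure, and offer the key as a tentative distance to every reported element.

Events are extracted in nondecreasing order of key. So each structure reports $h$ at the least key among the events of elements $g$ that have an arc to $h$ within a window of that structure. Since $\lambda_j$ is nondecreasing in $j$, the least key offered to $h$ is the minimum of $\operatorname{dist}'(g)+\operatorname{len}'(g\to h)$ over the remaining arcs of type 1. Hence the distances are correct. There are $O(\log L)$ structures, which gives the time bound.

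Let $D'$ be the least value of $\operatorname{dist}'$ on a deficient element. By Lemma 19, a shortest path under the true lengths uses no omitted arc. Thus $D/4\le D'\le D\le L$. If $D'=0$, then $D=0$.

Otherwise, let $\delta=\max\{0,D'-\operatorname{dist}'\}$. It vanishes on the deficient elements. On a remaining arc, $\delta(x)-\delta(y)\le\operatorname{len}'\le\operatorname{len}$. On an omitted arc, $\delta(x)-\delta(y)\le L<\operatorname{len}$. So $\delta$ is valid. It equals $D'$ on all surplus elements, so applying it shortens every path from a surplus element to a deficient element by exactly $D'\ge D/4$. ∎

### 5.5 Augmenting

*Proof of Lemma 11.* The distance $D$ is an integer at most $L$, so $O(\log L)$ applications of Lemma 20 reduce it to zero.

Run breadth-first search from the surplus elements along the arcs of length zero. The arcs of type 1 are supplied by Lemma 18(b), with single integers as intervals. This gives a zero-length path from a surplus element to a deficient element with as few arcs as possible.

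For each arc $g\to h$ of type 1 on the path, replace $g$ by $h$ in $S_1$. For each arc $h\to\bar h$ of type 2, replace $\bar h$ by $h$ in $S_2$.

The arcs of type 2 belong to distinct edges, so $S_2$ remains a base. For $S_1$, list the arcs $g_i\to h_i$ of type 1 in increasing order of $p_1(g_i)=p_1(h_i)$, breaking ties by their order along the path. Let $i<j$.

- If $p_1(g_i)<p_1(h_j)$, then $S_1-g_i+h_j$ is not a base, by (II).
- If the weights are equal and $S_1-g_i+h_j$ were a base, then $g_i\to h_j$ would be a shortcut of length zero. This contradicts the choice of the path.

By Fact 4(b), $S_1$ remains a base. All arcs used have length zero, so both bases keep their weights and (II) holds.

No arc enters a surplus element, and no arc leaves a deficient element. So each internal element of the path lies in both bases or in neither. In the first case it leaves both, and in the second case it joins both. The first element of the path either leaves $S_1$ or joins $S_2$. The last element either joins $S_1$ or leaves $S_2$.

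Hence one surplus element and one deficient element disappear, and no new ones are created. Invariants (I) and (III) and the sum $p_1+p_2$ are preserved. The total time is $k\,m^{1+o(1)}\log^2L$. ∎
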